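\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\lp}{\preccurlyeq}
\newcommand{\gp}{\succcurlyeq}

\title{Mean square errors for sums and differences of primes along arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Under the Generalized Riemann Hypothesis we estimate the errors in the
Hardy--Littlewood formulas for sums and differences of two primes of size
$X$, when the target runs over an arithmetic progression with $H$ terms.
The sum of the squared errors is $O(X^{7/3+\varepsilon})$ for
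$H\le X^{6/7}$, and $O(H^{2/5}X^{2+\varepsilon})$ for larger $H$,
uniformly in the common difference. This improves the classical bound
$H^{1/2}X^{2+\varepsilon}$ whenever $H$ exceeds $X^{2/3}$ by a power of
$X$. The longest progression gives the exponent $12/5$ in place of $5/2$
for the fourth moment of the prime exponential sum on the minor arcs.
\end{abstract}

\noindent\textbf{Mathematics Subject Classification (2020).}
Primary 11P32; Secondary 11L20, 11B30.

\noindent\textbf{Keywords.}
Goldbach problem, prime pairs, minor arcs, large values, three term relations.

\section{Introduction}

Let $E_+(N)$ be the number of even integers in $(2,N]$ that are not sums of
two primes, and let $E_-(N)$ be the number of even integers in $[2,N]$ that
are not differences of two primes. Both are expected to vanish. In 1924
Hardy and Littlewood~\cite{HL} deduced $E_+(N)\ll N^{1/2+\varepsilon}$ from
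the Generalized Riemann Hypothesis (GRH), and in 1992 Goldston~\cite{Go}
replaced $N^\varepsilon$ by $(\log N)^3$. Behind these results lies the bound
$X^{5/2+\varepsilon}$ for the sum over $n\le X$ of the squared error in the
conjectured formula for the number of representations of $n$.

The first unconditional power saving is due to Montgomery and
Vaughan~\cite{MV} in 1975. In 2026 Pintz and Alth\"ofer~\cite{PA} obtained the
exponent $7/12+\varepsilon$ from any fixed half plane free of zeros, using the
estimate of Maynard, Pandey and Radziwi\l\l~\cite{MPR}. Li and Liu~\cite{LL}
then recovered the strength of the Hardy--Littlewood theorem from such a half
plane with boundary below $11/12$, which is supplied by~\cite{OAI}. They bound
the fourth moment on the minor arcs by $X^{5/2}(\log X)^{100}$, and deduce
$E_\pm(N)\ll N^{1/2}(\log N)^{100}$. A formal proof of GRH for Dirichlet
$L$-functions has since been announced by Alp\"oge and Claude; see the account
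in~\cite{Yu}. We have not examined that proof, and we keep GRH as a stated
hypothesis. Granting it, the theorems below are unconditional.

The problem becomes finer when the target is restricted to $H$ values.
For intervals, unconditional asymptotic formulas for almost all targets were
given by Mikawa~\cite{Mi}, by Perelli and Pintz~\cite{PP}, and by Matom\"aki,
Radziwi\l\l\ and Tao~\cite{MRT}. Under GRH, Kaczorowski, Perelli and
Pintz~\cite{KPP} proved in 1993 that
$E_+(X+H)-E_+(X)\ll H^{1/2}(\log X)^{O(1)}$. Their mean square estimate has
size $H^{1/2}X^2$, apart from logarithms. Thus the same square root appears
at every length, and the theorem of Li and Liu is its instance at $H=X$.
In this paper we go below the square root for all lengths exceeding
$X^{2/3}$ by a power of $X$, and for every common difference.

We use the weights and arcs of~\cite{LL}. Put $e(t)=\exp(2\pi it)$ and
$L=\log X$. Let $w\in C_c^\infty((0,1))$ be fixed, with $0\le w\le1$ and $w=1$
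on $[1/8,7/8]$, and set
\[
 S_w(\alpha)=\sum_p(\log p)w(p/X)e(p\alpha).
\]
The major arcs $\mathfrak M(P)$ consist of those $\alpha\in\T=\mathbb R/\Z$ for
which $\|r\alpha\|\le P/X$ for some integer $1\le r\le P$. Their complement
is $\mathfrak m(P)$. The weighted numbers of solutions of $p_1+p_2=n$ and of
$p_2-p_1=n$ are
\[
 R_+(n)=\int_\T S_w(\alpha)^2e(-n\alpha)\,d\alpha,\qquad
 R_-(n)=\int_\T |S_w(\alpha)|^2e(-n\alpha)\,d\alpha .
\]
We write $R_{\pm,\mathfrak m}(n)$ for the same integrals over
$\mathfrak m(X^\kappa)$. Finally put
\[
 \Delta(H)=\begin{cases}X^{1/3},&H\le X^{6/7},\\
 H^{2/5},&H>X^{6/7}.\end{cases}
\]

\begin{theorem}\label{thm:minor}
Assume GRH, and fix $1/3\le\kappa<1/2$ and $\varepsilon>0$. For every
arithmetic progression $\mathcal P$ of $H$ integers in $[1,X]$,
\begin{equation}\label{eq:main}
 \sum_{n\in\mathcal P}|R_{\pm,\mathfrak m}(n)|^2
 \ll_{w,\varepsilon}X^{2+\varepsilon}\Delta(H).
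\end{equation}
In particular the sum is $O(X^{7/3+\varepsilon})$ when $H\le X^{6/7}$, and
\begin{equation}\label{eq:fourth}
 \int_{\mathfrak m(X^\kappa)}|S_w(\alpha)|^4\,d\alpha
 \ll_{w,\varepsilon}X^{12/5+\varepsilon}.
\end{equation}
\end{theorem}

Let $\mathfrak S(n)=\sum_{r\ge1}\mu(r)^2c_r(n)/\varphi(r)^2$ be the singular
series, where $c_r$ is the Ramanujan sum, and let
\[
 I_+(n)=\int_{\mathbb R} w(x/X)w((n-x)/X)\,dx,\qquad
 I_-(n)=\int_{\mathbb R} w(x/X)w((n+x)/X)\,dx .
\]

\begin{theorem}\label{thm:asymp}
Assume GRH. With $\mathcal P$ as in Theorem~\ref{thm:minor},
\[
 \sum_{n\in\mathcal P}|R_\pm(n)-\mathfrak S(n)I_\pm(n)|^2
 \ll_{w,\varepsilon}X^{2+\varepsilon}\Delta(H).
\]
Consequently $E_\pm(N)\ll_\varepsilon N^{2/5+\varepsilon}$, and a progression
in $[N/2,N]$ with at most $N^{6/7}$ terms contains
$O_\varepsilon(N^{1/3+\varepsilon})$ of the integers counted by $E_\pm(N)$.
\end{theorem}

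The bound for short progressions does not follow from \eqref{eq:fourth}.
To obtain it by completing the sum, one would need the exponent $7/3$ for the
whole fourth moment. We do not prove this, and we remain far from the
conjectural bound $HX^{1+\varepsilon}$ in Theorem~\ref{thm:asymp}.

The proof studies the frequencies near which $S_w$ has a large mean square.
GRH shows that few of them lie near the fractions with any one denominator.
A bilinear decomposition shows that many of their multiples fall into one
small set. That set then has many linear relations among three of its
elements, since the multipliers do. The first property bounds the number of
such relations from above, and the comparison gives
Proposition~\ref{prop:dilates}.

As in~\cite{LL}, the level set is taken from the complete prime sum before a
product is selected. The count of pairs in Section~\ref{sec:dilates} is a form
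of the Hal\'asz--Montgomery method~\cite{Mo}, and Lemma~\ref{lem:mean} is akin
to the estimate of Guth and Maynard~\cite{GM} for sums over affine maps. The
use of three term relations on a union of lines goes back to Bourgain's work
on Kakeya sets~\cite{Bo}. Counting them with a majorant that has small Fourier
coefficients is familiar from Green~\cite{Gr}.

Section~\ref{sec:sparse} contains the only use of GRH.
Section~\ref{sec:count} collects counting lemmas, which are combined in
Section~\ref{sec:dilates}. The decomposition of $S_w$ is given in
Section~\ref{sec:decomp}, and the theorems are proved in
Section~\ref{sec:proofs}.

Throughout, $\eta>0$ is small and fixed, and $X$ is large in terms of $\eta$
and $w$. Implied constants may depend on these two. We write $A\lp B$, or
$B\gp A$, if $A\ll X^{C\eta}B$ with an absolute constant $C$. Terms $O(\eta)$
also have absolute constants. The $j$-fold divisor function is $\tau_j$. For
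an integer $J\ge1$ we put $\T_J=J^{-1}\Z/\Z$ and
$\lfloor x\rfloor_J=\lfloor Jx\rfloor/J\in\T_J$. Fej\'er's kernel is
$F_K(x)=\sum_{|k|<K}(1-|k|/K)e(kx)\ge0$.

\section{Mean values near fractions and sparse level sets}\label{sec:sparse}

Put $\mathcal W(\xi)=\int w(x/X)e(x\xi)\,dx$, so that
$\mathcal W(\xi)\ll X(1+X|\xi|)^{-2}$. If $a/r$ has denominator $r'$ in lowest
terms, write
\[
 \mathcal E(a/r,\xi)=S_w(a/r+\xi)-\frac{\mu(r')}{\varphi(r')}\mathcal W(\xi).
\]
The first lemma is classical in substance; compare~\cite{KPP}.

\begin{lemma}\label{lem:grh}
Assume GRH. For $1\le r\le X$ and $0<\Xi\le2$,
\[
 \sum_{a\bmod r}\int_{-\Xi}^{\Xi}|\mathcal E(a/r,\xi)|^2\,d\xi
 \ll r(1+X\Xi)L^2 .
\]
\end{lemma}

\begin{proof}
For a character $\chi$ modulo $r$, let $\lambda_\chi$ be the measure with mass
$\chi(p)(\log p)w(p/X)$ at each prime, from which $w(x/X)\,dx$ is subtracted
if $\chi$ is principal. The smooth explicit formula and GRH give
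\[
 D_\chi(v):=\int x^{-iv}\,d\lambda_\chi(x)\ll X^{1/2}\log(2r(2+|v|))
 \qquad(v\in\mathbb R);
\]
see \cite[Chapter~5]{IK} or \cite[Lemma~2.2]{LL}. For the principal character
the subtracted integral is the residue at the pole. Higher prime powers
contribute $O(X^{1/2})$.

Put $\mathcal E_\chi(\xi)=\int e(x\xi)\,d\lambda_\chi(x)$ and $T=1+X\Xi$. Let
$g$ be supported in $[-\Xi,\Xi]$, with $\|g\|_2=1$. Fix
$u\in C_c^\infty((0,\infty))$ equal to one on the support of $w$, and set
$G(x)=u(x/X)\int g(\xi)e(x\xi)\,d\xi$. By Plancherel's theorem,
$\int|G|^2\,dx/x\ll1/X$ and $\int|xG'|^2\,dx/x\ll T^2/X$. Hence
$\widetilde G(v)=\int G(x)x^{iv}\,dx/x$ satisfies
$\int|\widetilde G(v)|^2(1+v^2/T^2)\,dv\ll1/X$. Mellin inversion and Cauchy's
inequality give
\[
 \int g(\xi)\mathcal E_\chi(\xi)\,d\xi
 =\frac1{2\pi}\int\widetilde G(v)D_\chi(v)\,dv\ll T^{1/2}L .
\]
By duality, $\int_{-\Xi}^\Xi|\mathcal E_\chi|^2\ll TL^2$. Since
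$c_r(a)/\varphi(r)=\mu(r')/\varphi(r')$, we have
\[
 \mathcal E(a/r,\xi)=\frac1{\varphi(r)}\sum_{b\bmod r}e(ab/r)
 \sum_{\chi\bmod r}\overline\chi(b)\mathcal E_\chi(\xi)+O(L),
\]
where the error comes from primes dividing $r$. By orthogonality, the squared
moduli of the first term sum over $a$ to
$(r/\varphi(r))\sum_\chi|\mathcal E_\chi(\xi)|^2$. The lemma follows.
\end{proof}

We call a set $\Gamma\subseteq\T_H$ \emph{$(H,V)$-sparse} if
\begin{equation}\label{eq:sparse}
 \#\{\gamma\in\Gamma:\|t\gamma\|\le U/H\}\le U/V
\end{equation}
for every integer $t\ge1$ and every real $U\ge t$. Subsets of a sparse set are
sparse.

From now on $\mathfrak m=\mathfrak m(X^{1/3})$, the integer $H$ is a power of
two, and $q\ge1$ is an integer with $qH\le X$. For $\gamma\in\T_H$ put
\[
 \mathcal C_\gamma=\{\alpha\in\T:\lfloor q\alpha\rfloor_H=\gamma\},\qquad
 \psi(\gamma)=\frac HX\int_{\mathcal C_\gamma\cap\mathfrak m}|S_w(\alpha)|^2\,d\alpha .
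\]
The sets $\mathcal C_\gamma$ partition $\T$ and have measure $1/H$. Parseval's
identity gives
\begin{equation}\label{eq:parseval}
 \sum_\gamma\psi(\gamma)\ll HL .
\end{equation}

\begin{lemma}\label{lem:level}
Assume GRH. If $V\ge X^{1/3}$, then $\{\gamma:\psi(\gamma)\ge X^\eta V\}$ is
$(H,V)$-sparse.
\end{lemma}

\begin{proof}
For $U\ge H$ use \eqref{eq:parseval}. Let $t\le U<H$, and put $r=tq$ and
$\Xi=2U/(rH)$. If $\|t\gamma\|\le U/H$, then each $\alpha\in\mathcal C_\gamma$
can be written as $a/r+\xi$ with $|\xi|\le\Xi$. If also
$\alpha\in\mathfrak m$, then $r'(1+X|\xi|)>X^{1/3}$, and so
$S_w(\alpha)=\mathcal E(a/r,\xi)+O(X^{2/3}L)$. The last term contributes
$O(X^{1/3}L^2)$ to $\psi(\gamma)$, which is negligible. By
Lemma~\ref{lem:grh}, the number of such $\gamma$ in the level set is
\[
 \ll\frac1{X^\eta V}\cdot\frac HX\left(tq+\frac{XU}H\right)L^2
 \ll\frac{UL^2}{X^\eta V}. \qedhere
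\]
\end{proof}

\section{Counting lemmas}\label{sec:count}

We use two majorants. For fixed $C\ge1$ and any $Y\ge1$, a Fej\'er kernel of
suitable order gives numbers $0\le c_t\le1$ such that, for all $x\in\T$,
\begin{equation}\label{eq:fejer}
 \mathbf 1_{\|x\|\le C/Y}\ll_C\frac1Y\sum_{|t|\le Y}c_te(tx),
\end{equation}
the right side being nonnegative. Also fix a Schwartz function $\omega\ge0$
with $\omega\ge1$ on $[-2,2]$ and with Fourier transform supported in
$[-1,1]$. For $\Gamma\subseteq\T_H$ and $Y\ge1$, Poisson summation gives
\begin{equation}\label{eq:theta}
 \Theta_Y(t):=\sum_{\gamma\in\Gamma}\sum_{l\in\Z}\omega(l/Y)e(lt\gamma)
 \ll Y\,\#\{\gamma\in\Gamma:\|t\gamma\|\le1/Y\}.
\end{equation}

\begin{lemma}\label{lem:basic}
Let $\Gamma$ be nonempty and $(H,V)$-sparse. Then $|\Gamma|\le H/V$ and
$V\le H^{1/2}$. Moreover
\begin{gather}
 \Theta_Y(t)\ll H/V\qquad(1\le|t|\le H/Y),\label{eq:decay}\\
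 \#\{1\le t\le U:\|t\gamma\|\le U/H\}\ll U/V+U^2/H
 \qquad(\gamma\in\Gamma,\ U\ge1).\label{eq:bohr}
\end{gather}
\end{lemma}

\begin{proof}
The first three claims follow from \eqref{eq:sparse}. Take respectively $U=H$,
then $U=H^{1/2}$ with $t$ given by Dirichlet's theorem, and then $U=H/Y$. For
the last claim, consider the lattice $\{(t,H(t\gamma-a)):t,a\in\Z\}$ of
covolume $H$. By \eqref{eq:sparse} and $V\le H$, its nonzero vectors have
maximum norm at least $V$. It therefore has $O(U/V+U^2/H)$ nonzero points in
$[-U,U]^2$.
\end{proof}

\begin{lemma}\label{lem:mean}
Let $J\le X$, $K\ge1$ and $\mathcal A\subseteq\T_J$, and put
$\widehat{\mathcal A}(n)=\sum_{\beta\in\mathcal A}e(n\beta)$. Then
\[
 \sum_{1\le|t|\le2J/K}\Bigl(\sum_{1\le|k|\le K}|\widehat{\mathcal A}(kt)|\Bigr)^2
 \lp KJ|\mathcal A|.
\]
\end{lemma}

\begin{proof}
By Cauchy's inequality and the divisor bound, the left side is
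$\lp K\sum_{|n|\le2J}|\widehat{\mathcal A}(n)|^2$. Now use orthogonality
modulo $J$.
\end{proof}

The next lemma shows that two points of a sparse set seldom have two
independent pairs of nearly equal multiples.

\begin{lemma}\label{lem:collide}
Let $\Gamma$ be $(H,V)$-sparse, let $1\le M^3\le X^{-3\eta}H$, and fix
$\rho\in\Gamma$. The number of $\rho'\in\Gamma$ and integers
$m_1,m_2,m_1',m_2'\in[1,2M]$ with
\[
 \|m_i\rho-m_i'\rho'\|\le6M/H\quad(i=1,2),\qquad m_1m_2'\ne m_2m_1'
\]
is $\lp M^4/V^2+M^6/(HV)$.
\end{lemma}

\begin{proof}
Fix a point $\rho'$ that occurs, and real representatives of $\rho,\rho'$.
Let $n(\rho')$ be the number of integer vectors $v=(m,m',j)$ with
$1\le m,m'\le2M$ for which $\delta(v)=m\rho-m'\rho'-j$ has modulus at most
$6M/H$. The determinant of any three of them is $O(M^3/H)$, and hence is zero.
They therefore span a plane. Its primitive integer normal $\mathbf n$ has a
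nonzero third coordinate $t$, and we take $t>0$.

Choose two of the vectors with $v_1\times v_2=k\mathbf n$ and $k>0$ maximal.
All the others have the form $xv_1+yv_2$ with $|x|,|y|\le1$, so
$n(\rho')\le9k$. We have $kt=m_1m_2'-m_2m_1'$ and
\begin{align*}
 kt\rho-(m_2'j_1-m_1'j_2)&=m_2'\delta(v_1)-m_1'\delta(v_2),\\
 kt\rho'-(m_2j_1-m_1j_2)&=m_2\delta(v_1)-m_1\delta(v_2).
\end{align*}
The integers in parentheses are, up to sign, coordinates of $v_1\times v_2$.
They are thus divisible by $k$. It follows that if $n(\rho')\ge n_0$ and
$U=216M^2/n_0$, then $t\le U$ and $\|t\rho\|,\|t\rho'\|\le U/H$.

By \eqref{eq:bohr} and \eqref{eq:sparse}, the number of such $\rho'$ is
$\ll(U/V+U^2/H)U/V$. The required count is at most
$\sum_{\rho'}n(\rho')^2$, and summing over dyadic $n_0$ gives the result.
\end{proof}

\begin{lemma}\label{lem:relations}
Let $1\le M\le X$, and let $A_1,A_2$ be sets of $d\ge1$ integers each in
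$[1,2M]$. Put $K=\lceil X^{2\eta}M/d\rceil$. Then there are $\gg K^2d^3/M$
solutions of
\[
 k_1m_1+k_2m_2+k_3m_3=0,\qquad m_1,m_3\in A_1,\quad m_2\in A_2,\quad
 1\le|k_i|\le K.
\]
Each pair $(m_1,m_2)$ occurs in $\lp K^2$ of them.
\end{lemma}

\begin{proof}
Put $A_3=A_1$ and $Z_i(\xi)=\sum_{m\in A_i}(F_K(m\xi)-1)$. The number of
solutions is at least $\int_\T Z_1Z_2Z_3$. For $|\xi|\le1/(20KM)$ we have
$Z_i(\xi)\gg Kd$, so this interval contributes $\gg K^2d^3/M$.

Where the product is negative, one of its factors lies in $[-d,0)$. The
integral of its negative part is therefore at most $3d\max_i\|Z_i\|_2^2$.
The divisor bound applied to $km=k'm'$ gives $\|Z_i\|_2^2\ll X^\eta Kd$. As
$K^2d^3/M\ge X^{2\eta}Kd^2$, the negative part is negligible. The last claim
follows by choosing $k_1,k_2$ and applying the divisor bound to $k_3m_3\ne0$.
\end{proof}

\begin{lemma}\label{lem:gcd}
Let $A$ be a nonempty set of integers in $[1,X]$. There are an integer $g\ge1$
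and sets $A_1,A_2\subseteq\{m\in\Z:gm\in A\}$, each with at least
$\frac12X^{-2\eta}|A|$ elements, such that $(m_1,m_2)\le X^{2\eta}$ for all
$m_1\in A_1$ and $m_2\in A_2$. If the elements of $A$ are pairwise coprime,
then $g=1$ or $g\in A$.
\end{lemma}

\begin{proof}
Choose $g$ to maximize $g^\eta|A\cap g\Z|$. This gives the last assertion.
The set $A'=\{m:gm\in A\}$ satisfies $|A'|\ge X^{-\eta}|A|$ and
$|A'\cap s\Z|\le s^{-\eta}|A'|$ for all $s\ge1$. For each $m_1\in A'$, at most
$\tau_2(m_1)X^{-\eta^2}|A'|\le|A'|/2$ elements $m_2\in A'$ therefore have
$(m_1,m_2)>X^\eta$.

Colour the primes red or blue, independently and with equal probabilities. Let
$A_1$ consist of the elements of $A'$ whose blue part is at most $X^\eta$, and
$A_2$ of those whose red part is at most $X^\eta$. The condition on common
divisors then holds. Suppose that $m_1,m_2\in A'$ and $(m_1,m_2)\le X^\eta$.
With probability at least $1/\tau_2(m_1m_2)\ge X^{-\eta}$, a prime dividing
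$m_1m_2$ is red exactly when its exponent in $m_1$ is at least its exponent in
$m_2$. In that event $m_1\in A_1$ and $m_2\in A_2$. Hence some colouring has
$|A_1||A_2|\ge\frac12X^{-\eta}|A'|^2$, which suffices.
\end{proof}

\section{Multiples of a sparse set}\label{sec:dilates}

The quantity $Q$ below measures the contribution of one level set to
$H^{-1}\sum_\gamma\psi(\gamma)^2$. Lemma~\ref{lem:basic} gives
$Q\le V\le H^{1/2}$, which corresponds to the classical estimate.

\begin{proposition}\label{prop:dilates}
Let $\Gamma$ be nonempty and $(H,V)$-sparse, and put $Q=|\Gamma|V^2/H$. Let
$M\le H$ be a power of two, let $J=H/M$, and let $\mathcal M$ be a set of
integers in $[M,2M)$. Suppose that $d\ge1$ and $B\subseteq\T_J$ satisfy
\begin{equation}\label{eq:B}
 |B|\lp\frac{Hd^2}{VM^2},
\end{equation}
and that for each $\gamma\in\Gamma$ there are $d$ integers $m\in\mathcal M$
with $\lfloor m\gamma\rfloor_J\in B$. Then either $V\lp M$, or both of the
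following hold.
\begin{enumerate}
\item[(i)] $Q\lp H^{2/3}/M$.
\item[(ii)] If the elements of $\mathcal M$ are pairwise coprime, then
$Q\lp(H/M)^{1/2}+(HV/M^3)^{1/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $C_0$ be a large absolute constant. The constants hidden in $\lp$ below
do not depend on it. We may assume that $V\ge X^{C_0\eta}M$. For each $\gamma$
select exactly $d$ of the given multipliers.

\emph{Step 1. Large multipliers.}
Count the quadruples $(m,\gamma,m',\gamma')$ with
$\lfloor m\gamma\rfloor_J=\lfloor m'\gamma'\rfloor_J$. Cauchy's inequality and
\eqref{eq:B} bound their number from below, and \eqref{eq:fejer} bounds it
from above. Thus
\[
 \frac{|\Gamma|^2VM^2}H\lp\frac1J\sum_{|t|\le J}|\Theta_M(t)|^2 .
\]
The term $t=0$ is $O(|\Gamma|^2M^3/H)$ and is negligible. By
\eqref{eq:theta} and \eqref{eq:bohr},
$\sum_{1\le|t|\le J}|\Theta_M(t)|\ll|\Gamma|J$. In view of \eqref{eq:decay},
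the other terms contribute $O(|\Gamma|H/V)$. Hence $Q\lp H/M^2$. This proves
(i) and (ii) if $M^3>X^{-3\eta}H$. For smaller $M$ we have
$(H/M)^{1/2}\le H^{2/3}/M$. We may therefore assume that
\begin{equation}\label{eq:assume}
 M^3\le X^{-3\eta}H,\qquad Q\ge X^{C_0\eta}(H/M)^{1/2}.
\end{equation}

\emph{Step 2. Removal of common factors.}
Call $\beta\in B$ \emph{popular} if $\beta=\lfloor m\gamma\rfloor_J$ for at
least $|\Gamma|d/(4|B|)$ selected pairs $(m,\gamma)$. At most a quarter of the
pairs lead to other points. Hence at least half of the $\gamma$ have at least
$d/2$ multipliers leading to popular points. For each such $\gamma$, apply
Lemma~\ref{lem:gcd} to these multipliers. We obtain an integer $g_\gamma$ and
two sets, which we reduce to exactly $d_0=\lceil X^{-3\eta}d\rceil$ elements
each.

By dyadic pigeonholing there are powers of two $G\le M$ and $\nu$ with the
following property. Put $H_1=H/G$ and $M_1=M/G$. There is a set
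$\Gamma_1\subseteq\T_{H_1}$ with $\nu|\Gamma_1|\gp|\Gamma|$, each point of
which equals $\lfloor g_\gamma\gamma\rfloor_{H_1}$ for at least $\nu$ points
$\gamma$ having $G\le g_\gamma<2G$. For a fixed $g$ in this range, the map
$\gamma\mapsto\lfloor g\gamma\rfloor_{H_1}$ is at most $g$ to one on $\T_H$.
Thus $\nu\le2G^2$.

Let $t\le U$, and suppose that $\rho\in\Gamma_1$ has $\|t\rho\|\le U/H_1$.
Its preimages satisfy $\|tg_\gamma\gamma\|\le2GU/H$ and $tg_\gamma\le2GU$.
Apply \eqref{eq:sparse} for each of the $G$ possible values of $g_\gamma$.
We find that $\Gamma_1$ is $(H_1,V_1)$-sparse, where
\begin{equation}\label{eq:V1}
 V_1=\frac{\nu V}{2G^2}\le\min\bigl(V,(H/G)^{1/2}\bigr).
\end{equation}
The last bound is from Lemma~\ref{lem:basic}.

For each $\rho\in\Gamma_1$ choose one preimage $\gamma$, and denote its two
sets by $A_1(\rho)$ and $A_2(\rho)$. They lie in $(M_1/2,2M_1)$. For $m$ in
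either set, the point $\beta(\rho,m)=\lfloor mg_\gamma\gamma\rfloor_J$ is
popular, and
\begin{equation}\label{eq:near}
 \|m\rho-\beta(\rho,m)\|\le3/J=3M_1/H_1 .
\end{equation}
Count the solutions of $\beta(\rho,m)=\beta(\rho',m')$ as in Step~1, but bound
the nonzero frequencies by Lemma~\ref{lem:mean}. This gives
\[
 \frac{|\Gamma_1|^2VM^2}H\lp\frac{|\Gamma_1|^2M_1^2}J+M_1^2|\Gamma_1|.
\]
The first term on the right is again negligible, so $|\Gamma_1|\lp H/(VG^2)$.
Therefore
\begin{equation}\label{eq:QV1}
 Q\lp V_1 .
\end{equation}
In particular $V_1\ge(H/M)^{1/2}$, by \eqref{eq:assume}.

\emph{Step 3. Pairs of points.}
Consider the triples $(\rho,m_1,m_2)$ with $\rho\in\Gamma_1$ and
$m_i\in A_i(\rho)$. Two of them \emph{collide} if they give the same pair
$(\beta(\rho,m_1),\beta(\rho,m_2))$. A collision with $(\rho',m_1',m_2')$
implies that $\|m_i\rho-m_i'\rho'\|\le6M_1/H_1$. We call it \emph{proper} if
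$m_1m_2'\ne m_2m_1'$.

Each triple takes part in $\lp1$ collisions that are not proper. Indeed, in
such a collision $m_i=su_i$ and $m_i'=s'u_i$, with $(u_1,u_2)=1$ and
$s,s'\le X^{2\eta}$. For $\theta=s\rho-s'\rho'$ there are integers $j_i$ with
$|u_i\theta-j_i|\le6M_1/H_1$. Then $|j_1u_2-j_2u_1|<1$, so $u_1\mid j_1$ and
$\|\theta\|\le12X^{2\eta}/H_1$. This leaves $\lp1$ choices for $s'$ and $\rho'$.

By Lemma~\ref{lem:collide}, the number of proper collisions involving a given
$\rho$ is
\[
 \lp\frac{M_1^4}{V_1^2}+\frac{M_1^6}{H_1V_1}\ll D,
 \qquad\text{where } D=\frac{M^5}{G^4H}.
\]
There are $|\Gamma_1|d_0^2$ triples and at most $|B|^2$ pairs. Cauchy's
inequality gives $|\Gamma_1|d^4\lp|B|^2(d^2+D)$. By \eqref{eq:B} and
$\nu\le2G^2$,
\[
 Q\lp\frac{G^2H}{M^4}(d^2+D)\le\frac{G^2Hd^2}{M^4}+M .
\]
The term $M$ is negligible by \eqref{eq:assume}. Using \eqref{eq:assume} again,
we obtain
\begin{equation}\label{eq:dlarge}
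 d^3\gp X^{C_0\eta}\frac{M^{21/4}}{G^3H^{3/4}}
 \ge X^{C_0\eta}\frac{M^6}{G^5H}=X^{C_0\eta}M_1D .
\end{equation}

\emph{Step 4. Relations among three points.}
Put $K=\lceil X^{2\eta}M_1/d_0\rceil$, so that $K\le J$. Let $\Sigma$ count the
solutions of
\[
 \|k_1\beta_1+k_2\beta_2+k_3\beta_3\|\le9K/J
\]
in popular points $\beta_i$ and integers $1\le|k_i|\le K$. For each $\rho$,
Lemma~\ref{lem:relations} provides $\gg K^2d_0^3/M_1$ relations among its
multipliers. By \eqref{eq:near}, each gives a solution counted by $\Sigma$.
Discard the relations for which $(\rho,m_1,m_2)$ has a proper collision. There
are $\lp K^2D$ of these, which is negligible by \eqref{eq:dlarge}. Since
$m_1,m_2$ and the $k_i$ determine $m_3$, each solution arises from $\lp1$ of
the remaining relations. Thus
\begin{equation}\label{eq:lower}
 \Sigma\gp\frac{|\Gamma|K^2d^3}{\nu M_1}.
\end{equation}

For an upper bound, write $\beta_3=\lfloor m\gamma\rfloor_J$ with $\gamma$ in
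the original set $\Gamma$. This is possible in at least $|\Gamma|d/(4|B|)$
ways. Put $l=k_3m$, so that $1\le|l|\le2KM$. The divisor bound and
\eqref{eq:fejer} give
\begin{align*}
 \frac{|\Gamma|d}{|B|}\,\Sigma
 &\lp\frac KJ\sum_{|t|\le J/K}
 \Bigl|\sum_{1\le|k|\le K}\widehat B(kt)\Bigr|^2|\Theta_{KM}(t)|\\
 &\lp\frac{K^4|B|^2|\Gamma|M^2}H+\frac{K^2|B|H}V .
\end{align*}
The first term comes from $t=0$. For the second we used \eqref{eq:decay} and
Lemma~\ref{lem:mean}. Now insert \eqref{eq:lower}, \eqref{eq:B},
$K\lp M_1/d$ and $|\Gamma|=QH/V^2$. The powers of $d$ cancel, leaving
\[
 Q^2\lp\frac\nu{G^3}\,\frac{HQ}{VM}+\frac\nu G\,\frac{HV}{M^3}.
\]
Since $Q\le V$, the first term is $O(H/M)$, and is negligible by
\eqref{eq:assume}. Hence
\begin{equation}\label{eq:key}
 Q^2\lp GV_1H/M^3 .
\end{equation}

Multiplying \eqref{eq:key} by \eqref{eq:QV1} and using \eqref{eq:V1}, we get
$Q^3\lp H^2/M^3$. This is (i). In the situation of (ii), Lemma~\ref{lem:gcd}
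shows that $G=1$ or $G=M$. If $G=1$, then \eqref{eq:key} gives
$Q^2\lp HV/M^3$. If $G=M$, then \eqref{eq:V1} and \eqref{eq:QV1} give
$Q\lp(H/M)^{1/2}$.
\end{proof}

\section{Products of prime powers as multipliers}\label{sec:decomp}

Part (ii) of the proposition requires coprime multipliers. We therefore
continue Heath-Brown's decomposition until every variable is a prime power.

\begin{lemma}\label{lem:decomp}
There is a family of at most $X^\eta$ trigonometric polynomials $F$ such that
\[
 S_w(\alpha)=\sum_FF(\alpha)+O(X^{2/3+\eta})\qquad(\alpha\in\mathfrak m).
\]
To each $F$ belongs a finite list $a_1\ge a_2\ge\cdots>0$ with sum $1$ and
$a_1\le1/3+O(\eta)$. For every nonempty sublist, with sum $a$, one has
\begin{equation}\label{eq:major}
 |F(\alpha)|\le\sum_M\sum_{m\in\mathcal M_M}\Phi_M(m\alpha)\qquad(\alpha\in\T).
\end{equation}
Here $M$ runs over powers of two of size $X^{a+O(\eta)}$, the set
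$\mathcal M_M\subseteq[M,2M)$ consists of integers coprime to $q$, and
$\Phi_M\ge0$ satisfies $\int_\T\Phi_M^2\lp X/M$. If the sublist has one entry,
the elements of each $\mathcal M_M$ are pairwise coprime.
\end{lemma}

\begin{proof}
With an error $O(X^{1/2})$ we replace $S_w$ by
$\sum_{(n,q)=1}\Lambda(n)w(n/X)e(n\alpha)$. Put $z=X^{1/3}$. Fix a smooth
function $W$ with values in $[0,1]$, equal to one on $(-\infty,1]$ and to zero
on $[2,\infty)$, and let $\mu_z(n)=\mu(n)W(n/z)$. As $\mu_z=\mu$ on $[1,z]$,
Heath-Brown's identity~\cite{HB} gives
\[
 \Lambda(n)=\sum_{j=1}^3(-1)^{j-1}\binom3j
 \bigl(\mu_z^{*j}*1^{*(j-1)}*\log\bigr)(n)\qquad(n\le X).
\]
In each variable $m$ with coefficient $1$ or $\log m$, insert
$1=W(m/z)+(1-W(m/z))$.

Suppose that a term contains a factor $1-W(m/z)$. The product $n$ of its other
variables is at most $X^{2/3}$. Remove the condition $(m,q)=1$ by M\"obius
inversion, and sum over $m$ by parts. The term is
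\[
 \ll X^{\eta/2}\sum_{s\mid q}\sum_{n\le X^{2/3}}
 \min\Bigl(\frac X{sn},\frac1{\|sn\alpha\|}\Bigr).
\]
For $s>X^{1/3}$ the inner sum is trivially $O(X^{2/3}L)$. Otherwise choose a
reduced fraction $b/r$ with $r\le X^{2/3}$ and $|rs\alpha-b|\le X^{-2/3}$.
Since $\alpha\in\mathfrak m$, we have $rs>X^{1/3}$. By \cite[Lemma~2.2]{Va}, the
inner sum is $\ll(X/(rs)+X^{2/3}+r)L\ll X^{2/3}L$. These terms are acceptable.

In the three remaining terms every variable is at most $2z$. Let $\mathcal R$
be the set of prime powers $r\le2z$ coprime to $q$, and put
$\ell(r)=\mathbf 1_{\mathcal R}(r)\Lambda(r)/\log r$. Write
$\exp^*u=\sum_{k\ge0}u^{*k}/k!$. On $[1,2z]$, the functions $\exp^*(\ell)$ and
$\exp^*(-\ell)$ are the restrictions of $1$ and $\mu$ to the integers coprime to
$q$. Make these substitutions. Next, Fourier inversion in $\log m$ writes each
of $W(m/z)$ and $W(m/z)\log m$, for $m\ge1$, as an integral of $m^{iv}$ against
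a measure of total variation $O(L^2)$. Each of the three terms thus takes the
form
\[
 \int\sum_nf(n)w(n/X)e(n\alpha)\,d\lambda,\qquad f=\exp^*(c\ell).
\]
Here $\lambda$ has total variation $L^{O(1)}$, and
$c(r)=\sum_i\pm r^{iv_i}$ depends on the integration variables and satisfies
$|c|\le6$.

Put $y_j=2^{(1+\eta)^j}$ for $j\ge0$, and let $u_j$ be the restriction of
$c\ell$ to $[y_j,y_{j+1})$. Only $O_\eta(\log L)$ indices occur. For vectors
$\mathbf k=(k_j)$ of nonnegative integers, let $f_{\mathbf k}$ be the
convolution of the functions $u_j^{*k_j}/k_j!$. Then
$f=\sum_{\mathbf k}f_{\mathbf k}$ and $|f_{\mathbf k}|\le\tau_6$. Moreover
$f_{\mathbf k}$ is supported in $[Y_{\mathbf k},Y_{\mathbf k}^{1+\eta}]$, where
$Y_{\mathbf k}=\prod_jy_j^{k_j}$. The vectors that contribute have $k_j\le2L$
and $\log Y_{\mathbf k}=(1+O(\eta))L$, and there are $X^{o(1)}$ of them. Let
$F$ be the contribution of one such vector to one of the three terms. Its list
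contains $k_j$ copies of $\log y_j/\log Y_{\mathbf k}$ for each $j$.

A sublist corresponds to a vector $\mathbf l\le\mathbf k$, and
\[
 f_{\mathbf k}=\prod_j\binom{k_j}{l_j}^{-1}\,f_{\mathbf l}*f_{\mathbf k-\mathbf l}.
\]
Let $\mathcal M_M$ consist of the integers in $[M,2M)$ that are products of
$l_j$ elements of $\mathcal R\cap[y_j,y_{j+1})$ for each $j$. Write
$w(x)=\int\widetilde w(v)x^{iv}\,dv$ with $\widetilde w$ integrable. Then
\eqref{eq:major} holds with
\[
 \Phi_M(\beta)=X^\eta\iint\Bigl|\sum_{n\le X/M}
 f_{\mathbf k-\mathbf l}(n)n^{iv}e(n\beta)\Bigr|\,|\widetilde w(v)|\,dv\,d|\lambda| .
\]
The bound for $\int\Phi_M^2$ follows from Minkowski's inequality and Parseval's
identity. Finally, distinct prime powers in $[M,2M)$ are coprime.
\end{proof}

\begin{corollary}\label{cor:values}
Let $F$ be one of these polynomials, and let $\Gamma$ be a nonempty
$(H,V)$-sparse set such that $(H/X)\int_{\mathcal C_\gamma}|F|^2\gp V$ for all
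$\gamma\in\Gamma$. Put $Q=|\Gamma|V^2/H$. If a nonempty sublist has sum $a$,
then
\begin{equation}\label{eq:any}
 V\lp X^a\quad\text{or}\quad Q\lp H^{2/3}X^{-a}.
\end{equation}
In addition,
\begin{equation}\label{eq:prime}
 V\lp X^{a_1}\quad\text{or}\quad
 Q\lp(HX^{-a_1})^{1/2}+(HVX^{-3a_1})^{1/2}.
\end{equation}
\end{corollary}

\begin{proof}
Apply Minkowski's inequality to \eqref{eq:major}. After passing to a subset
with $\gp|\Gamma|$ elements, there is a single $M$ such that
\[
 V^{1/2}\lp\sum_{m\in\mathcal M_M}
 \Bigl(\frac HX\int_{\mathcal C_\gamma}\Phi_M(m\alpha)^2\,d\alpha\Bigr)^{1/2}
 \qquad(\gamma\in\Gamma).
\]
If $M>H$, then $V\le M$ and we are done. Otherwise put $J=H/M$ and
\[
 \phi(x)=\frac1q\sum_{j\bmod q}\Phi_M\Bigl(\frac{x+j}q\Bigr)^2,\qquad
 \Omega(\beta)=\frac H{XM}\int_\beta^{\beta+3/J}\phi(x)\,dx\quad(\beta\in\T_J).
\]
Then $\sum_\beta\Omega(\beta)\lp H/M^2$. Since $(m,q)=1$,
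\[
 \frac HX\int_{\mathcal C_\gamma}\Phi_M(m\alpha)^2\,d\alpha
 =\frac HX\int_\gamma^{\gamma+1/H}\phi(m\xi)\,d\xi
 \le\Omega(\lfloor m\gamma\rfloor_J).
\]
For each $\gamma$, arrange the numbers $\Omega(\lfloor m\gamma\rfloor_J)$ in
decreasing order. As $\sum_{d\le M}1/d\ll L$, there is a $d$ for which the
$d$th number is $\gp V/d^2$. We may take $d$ to be a power of two and, on a
further subset, independent of $\gamma$. The set $B$ of points at which
$\Omega$ reaches this threshold satisfies \eqref{eq:B}.
Proposition~\ref{prop:dilates} now gives both assertions.
\end{proof}

\begin{lemma}\label{lem:lists}
Let $a_1\ge a_2\ge\cdots>0$ be a finite list with sum $1$.
\begin{enumerate}
\item[(i)] If $0<h\le1$, $a_1\le2h/5$ and no subsum lies in $[4h/15,2h/5]$, then
$a_1+a_2>2h/5$.
\item[(ii)] If $a_1\le1/3$ and no subsum lies in $[5/21,1/3]$, then
$a_1+a_2>8/21$.
\end{enumerate}
\end{lemma}

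\begin{proof}
(i) There is a $k\ge2$ with $a_1+\dots+a_{k-1}<4h/15$ and
$a_1+\dots+a_k>2h/5$. Then $a_k>2h/15$, and the first inequality forces $k=2$.

(ii) Call a subsum \emph{low} if it is below $5/21$, and \emph{high} if it
exceeds $1/3$. Every subsum is one or the other, and every entry is low. Call
an entry \emph{large} if it exceeds $2/21$. A low subsum stays low when entries
that are not large are added one at a time. Let $k$ be the number of large
entries. If $k\le5$, then $1<5/21+4a_2$, so $a_2>4/21$ and we are done.

Suppose that $k\ge6$. A large entry $a_i$ is \emph{heavy} if $i<k$ and
$a_i+a_k$ is high, and \emph{light} otherwise. Since $a_{k-1}+a_k\le1/3$, this
sum is low. Hence all light entries are below $1/7$, and any two of them have a
low sum. If there are $j$ heavy and $l$ light entries, the list splits into
$j+\lceil l/2\rceil$ low subsums. Thus $j+\lceil l/2\rceil\ge5$.

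A heavy entry has a high sum with any other large entry, and any three large
entries have a high sum. If $j\ge3$, we can form three disjoint high pairs. If
$j\le2$, then $l\ge9-2j$, and we can form $j$ high pairs and $3-j$ high
triples, all disjoint. In both cases the total exceeds $1$, a contradiction.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
A single term in \eqref{eq:main} is $O(X^2L^2)$. A longer progression can be
covered by four progressions of the form $\{n_0+jq:1\le j\le H\}$, where the
new $H$ is a power of two, does not exceed the old one, and satisfies $qH\le X$.
It suffices to treat one of these. Since
$\mathfrak m(X^\kappa)\subseteq\mathfrak m$,
\[
 \sum_{j=1}^H|R_{\pm,\mathfrak m}(n_0+jq)|^2
 \le2\int_{\mathfrak m}\int_{\mathfrak m}|S_w(\alpha)|^2|S_w(\alpha')|^2
 F_{2H}(q(\alpha-\alpha'))\,d\alpha\,d\alpha'.
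\]
On $\mathcal C_\gamma\times\mathcal C_{\gamma'}$ the kernel is
$O(H(1+H\|\gamma-\gamma'\|)^{-2})$. The right side is therefore
$\ll X^2H^{-1}\sum_\gamma\psi(\gamma)^2$.

Write $\Delta=\Delta(H)$. By \eqref{eq:parseval}, the points with
$\psi(\gamma)<X^{3\eta}\Delta$ contribute $\lp X^2\Delta$. By dyadic summation,
it remains to show that
\[
 \#\{\gamma:\psi(\gamma)\ge X^\eta V\}\lp H\Delta/V^2\qquad(V\ge X^{2\eta}\Delta).
\]
This set is $(H,V)$-sparse by Lemma~\ref{lem:level}. The error in
Lemma~\ref{lem:decomp} contributes only $O(X^{1/3+2\eta})$ to $\psi(\gamma)$.
The set thus splits into at most $X^\eta$ subsets $\Gamma$ to which
Corollary~\ref{cor:values} applies. We must prove $Q\lp\Delta$ for each of them.
Recall that $Q\le V$.

If $H>X^{6/7}$, apply Lemma~\ref{lem:lists}(i) with $H=X^h$. This is allowed
because $2h/5>12/35>1/3+O(\eta)$. If $H\le X^{6/7}$ and $a_1\le1/3$, apply
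part (ii). If $H\le X^{6/7}$ and $a_1>1/3$, consider the subsum $a_1$. In every
case one of the following holds:
\begin{enumerate}
\item[(a)] some subsum $a$ satisfies $H^{2/3}/\Delta\le X^a\lp\Delta$;
\item[(b)] $X^{a_1}\le\Delta$, $X^{a_1+a_2}\ge H^{2/3}/\Delta$ and
$X^{a_1}\ge H/\Delta^2$.
\end{enumerate}
For the shorter range we have used
$\frac23\cdot\frac67-\frac13=\frac5{21}$ and $\frac67-\frac23=\frac4{21}$.

In case (a), either alternative in \eqref{eq:any} gives $Q\lp\Delta$. In case
(b), apply \eqref{eq:any} with $a=a_1+a_2$. Either $Q\lp\Delta$, or
$V\lp X^{a_1+a_2}\le X^{2a_1}$. In the latter event \eqref{eq:prime} gives
\[
 Q\lp X^{a_1}+(HX^{-a_1})^{1/2}\ll\Delta .
\]
Taking $\eta$ small in terms of $\varepsilon$ proves \eqref{eq:main}.

To obtain \eqref{eq:fourth}, take $q=1$ and $X/2<H\le X$. The bound just proved
says that $\sum_\gamma\psi(\gamma)^2\lp X^{7/5}$. It did not use the conditions
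$0\le w\le1$ and $w=1$ on $[1/8,7/8]$, so it also holds for the weight
$w_1(x)=xw(x)$, and $S_w'=2\pi iXS_{w_1}$. Let $\psi_1$ be the function $\psi$
for this weight. If an interval $\mathcal C_\gamma$ lies in $\mathfrak m$, the
Sobolev inequality gives
\[
 \sup_{\mathcal C_\gamma}|S_w|^2\ll X\bigl(\psi(\gamma)+\psi_1(\gamma)\bigr).
\]
These intervals contribute $\lp X^{12/5}$ to the fourth moment. Every other
interval lies in an arc $|\alpha-a/r|\le3X^{1/3}/(rX)$ with $r\le X^{1/3}$. On
that arc, Lemma~\ref{lem:grh} for $w$ and $w_1$ and the Sobolev inequality give
$\mathcal E(a/r,\xi)\ll X^{2/3}L$. As in Lemma~\ref{lem:level}, it follows that
$S_w\ll X^{2/3}L$ at its points in $\mathfrak m$. By Parseval's identity, all
such points together contribute $\lp X^{7/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymp}]
Take $P=X^{1/3}$. The set $\mathfrak M=\mathfrak M(P)$ is the disjoint union of
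the arcs $\alpha=a/r+\xi$ with $r\le P$, $(a,r)=1$ and $|\xi|\le P/(rX)$. On it
write $S_w=\mathcal V+\mathcal E$, where
$\mathcal V=\mu(r)\mathcal W(\xi)/\varphi(r)$. Lemma~\ref{lem:grh} gives
\[
 \int_{\mathfrak M}|\mathcal E|^2\ll P^2L^2,\qquad
 \int_{\mathfrak M}|\mathcal V\mathcal E|^2
 \ll\sum_{r\le P}\frac{rX^2L^2}{\varphi(r)^2}\lp X^2 .
\]
For the second bound we split $1+X|\xi|$ dyadically. The terms quadratic in
$\mathcal E$ thus contribute $\lp X^{2/3}$ to each $R_\pm(n)$. By Bessel's
inequality, the mixed terms have sum of squares $\lp X^2$.

The term quadratic in $\mathcal V$ equals
\[
 \sum_{r\le P}\frac{\mu(r)^2c_r(n)}{\varphi(r)^2}\bigl(I_\pm(n)+O(Xr/P)\bigr),
\]
on completing the integral over $\xi$. Since $|c_r(n)|\le(r,n)$ and
\[
 \sum_{r\ge1}\frac{(r,n)}{\varphi(r)^2}\min(1,r/P)\lp\frac1P\qquad(1\le n\le X),
\]
it differs from $\mathfrak S(n)I_\pm(n)$ by $\lp X^{2/3}$. The errors on the
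major arcs therefore have sum of squares $\lp X^{7/3}$ over all $n\le X$.
Together with Theorem~\ref{thm:minor}, this proves the first assertion.

For even $n$ we have $\mathfrak S(n)\gg1$. Also $I_+(n)\ge X/4$ for
$X/2\le n\le X$, and $I_-(n)\ge X/4$ for $1\le n\le X/2$. An even integer in
these ranges without a representation thus contributes $\gg X^2$ to the sum of
squares. Take $X=N$ for sums and $X=2N$ for differences. This gives the bound
for progressions with at most $N^{6/7}$ terms. It also gives
$O(N^{2/5+\varepsilon})$ exceptions in $[N/2,N]$, and a dyadic summation bounds
$E_\pm(N)$.
\end{proof}

\end{document}
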